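\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\p}{\mathbb{P}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\res}{\upharpoonright}

\begin{document}

\title{Models as Side Conditions and Partition Relations on $\omega_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which part of Todor\v cevi\'c's theorem on partitions of $\omega_1$ can be lifted to $\omega_2$. Starting from a supercompact cardinal, and using models as side conditions, we force \textsf{CH} together with a dichotomy for graphs on $\omega_2$. The dichotomy refutes $\mathrm{Pr}_1(\omega_2,\omega_2,2,\omega_1)$. We also prove in \textsf{ZFC} that $\omega_2 \not\to (\omega_2,\omega_1^2+\omega)^2$. So $\omega_2 \to (\omega_2,\alpha)^2$ cannot hold for all $\alpha < \omega_2$.
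\end{abstract}

\maketitle

The relation $\lambda \to (\lambda,\alpha)^2$ says that every graph on $\lambda$ has an independent set of size $\lambda$ or a clique of order type $\alpha$. In the weaker relation $\lambda \to (\lambda,(\alpha:\beta))^2$, a clique of type $\alpha+\beta$ is replaced by sets $H < B$ of types $\alpha$ and $\beta$ such that every member of $H$ is adjacent to every member of $B$. Erd\H os and Rado (\cite{er}) proved that \textsf{CH} implies $\omega_2 \to (\omega_2,\omega_1+1)^2$. Hajnal (\cite{hajnal}) proved that under \textsf{GCH}, $\mu^+ \not\to (\mu^+,(\mu:2))^2$ for all regular $\mu$.

Todor\v cevi\'c (\cite{todor}) showed that on $\omega_1$ the picture can be very different. He forced the following dichotomy: a graph on $\omega_1$ either has an uncountable independent set, or has an uncountable set of vertices, each proper initial segment of which is covered by the neighborhoods of finitely many larger vertices. From this and Martin's axiom he deduced that $\omega_1 \to (\omega_1,\alpha)^2$ for all $\alpha < \omega_1$.

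To our knowledge it has been open whether either statement is consistent one cardinal higher. For the partition relation, see \cite{hl} and \cite{rt}. Laver (\cite{laver}) and Foreman and Hajnal (\cite{fh}) obtained positive results in which the independent set is only required to have a prescribed order type below $\omega_2$. In the dichotomy, finite sets must be replaced by countable sets, because of Shelah's theorem that $\mathrm{Pr}_1(\omega_2,\omega_2,\omega_2,\omega)$ holds (\cite{sh1}). The resulting statement is tied to his question of whether $\mathrm{Pr}_1(\omega_2,\omega_2,2,\omega_1)$ is a theorem of \textsf{ZFC} as well (see \cite{sh2}).

We settle both problems, in opposite directions. Let $(D)$ be the statement that for every family $\mathcal Z$ of at most $\omega_2$ subsets of $\omega_2$, one of the following holds:
\begin{enumerate}
\item[(I)] some subset of $\omega_2$ of size $\omega_2$ has countable intersection with every member of $\mathcal Z$;
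\item[(II)] there is $A \subseteq \omega_2$ of size $\omega_2$ such that for all $\gamma < \omega_2$, $A \cap \gamma$ is covered by countably many members of $\mathcal Z$.
\end{enumerate}

\begin{thmA}
If a supercompact cardinal is consistent, then so is $\textsf{CH} + (D)$. The principle $(D)$ implies the dichotomy for graphs on $\omega_2$, the failure of $\mathrm{Pr}_1(\omega_2,\omega_2,2,\omega_1)$, and $\omega_2 \to (\omega_2,(\alpha:n))^2$ for all $\alpha < \omega_1^\omega$ and $n < \omega$.
\end{thmA}

\begin{thmB}
\textsf{ZFC} proves that $\omega_2 \not\to (\omega_2,\omega_1^2+\omega)^2$.
\end{thmB}

Powers of $\omega_1$ are ordinal powers. We do not decide whether $\omega_2 \to (\omega_2,\omega_1+2)^2$ is consistent.

\bigskip

The side conditions for Theorem A resemble Krueger's adequate sets (\cite{krueger}). The models of a condition need not form an $\in$-chain. They are automatically membership related below an analogue of his comparison point, and a condition can be cut down to one of its models and amalgamated with an extension found there. Giving up $\in$-chains is also what provides a chain condition. The forcing is an iteration of length $\kappa^+$, with models of the kind introduced by Magidor (\cite{magidor}).

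We draw on several other sources. Iterations with side conditions are due to Neeman (\cite{neeman}) and Asper\'o and Mota (\cite{am}). A countable support iteration with uncountable models appears in \cite{krueger2}, and Magidor models are used as side conditions in \cite{mv}. Our residues come from Mitchell's strongly generic conditions (\cite{mitchell}), and our sparse sets behave like the complements of the measure one sets in Radin forcing (\cite{radin}). The use of reflection to preserve $\omega_2$ in a countably closed iteration goes back to Laver and Shelah (\cite{ls}). The main point of our argument is Proposition 4.6, in which a condition and its reflection are amalgamated by a transfinite process.

Sections 1 and 2 develop the side conditions. Sections 3 and 4 define the forcing poset and show that it preserves $\kappa$. Section 5 completes the proof of Theorem A. Section 6 proves Theorem B and can be read on its own.

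\section{Background Assumptions and Notation}

The following assumptions are in effect through the proof of Theorem 5.1. It is well known that they are consistent relative to a supercompact cardinal.

\bigskip

\noindent \textbf{Assumption 1}: $\kappa$ is supercompact.

\medskip

\noindent \textbf{Assumption 2}: $2^\kappa = \kappa^+$.

\begin{notation}
For $0 < \eta < \kappa^+$ fix a surjection $e_\eta : \kappa \to \eta$, and let $e_0 = \emptyset$. For $s < \kappa$, let $o(s,\eta) := \ot(e_\eta[s])$. For $X \subseteq \kappa \times \kappa^+$, the rows and columns of $X$ are
$$
X(s) := \{ \eta : (s,\eta) \in X \}, \qquad X^\eta := \{ s : (s,\eta) \in X \}.
$$
For $s$ inaccessible and $\nu < s^+$, let $H_{s,\nu} := H(\beth_{\nu+2}(s)^+)$.
\end{notation}

Every subset of $H(s^+)$ is a member of $H_{s,0}$. If $\mu < \nu$, then $H_{s,\mu}$ is a member of $H_{s,\nu}$ and is definable there from $s$ and $\mu$.

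\begin{definition}
An \emph{$(s,\nu)$-model} is the range of an elementary embedding $\pi : H_{t,\mu} \to H_{s,\nu}$ with inaccessible critical point $t < s$, where $\mu < t^+$, $\pi(t) = s$, and $\pi(\mu) = \nu$.

Let $J(s,\nu)$ be the set of $B \subseteq s$ for which there is $z \in H_{s,\nu}$ such that no $(s,\nu)$-model containing $z$ has its critical point in $B$.
\end{definition}

\begin{lemma}
The set $J(s,\nu)$ contains the bounded subsets of $s$, and is closed under subsets, unions of fewer than $s$ sets, and diagonal unions. For all $\alpha < \kappa^+$, every $z \in H_{\kappa,\alpha}$ belongs to a $(\kappa,\alpha)$-model.
\end{lemma}

\begin{proof}
For a bounded set, take $z$ to be a bound. For a union or a diagonal union, take $z$ to be a sequence of witnesses. For the last statement, let $i : V \to W$ witness that $\kappa$ is $|H_{\kappa,\alpha}|$-supercompact. In $W$, the set $i[H_{\kappa,\alpha}]$ is an $(i(\kappa),i(\alpha))$-model containing $i(z)$. Now use the elementarity of $i$.
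\end{proof}

In Section 3 we use these ideals to define a sequence of posets and names. Let $z_0 \in H_{\kappa,0}$ be the pair consisting of that sequence and $\langle e_\eta : \eta < \kappa^+ \rangle$. The definition of the posets will not refer to $z_0$.

\begin{notation}
An \emph{$\alpha$-model} is a $(\kappa,\alpha)$-model $N$ with $z_0 \in N$. Its critical point $N \cap \kappa$ is denoted by $\kappa_N$.
\end{notation}

\begin{lemma}
Let $N$ be an $\alpha$-model, with embedding $\pi$ and $j = \kappa_N$.
\begin{enumerate}
\item Every subset of $N$ of size less than $j$ is in $N$, and every member of $N$ of size less than $\kappa$ is a subset of $N$. Also $|N \cap H(\kappa^+)| = 2^j$, and $j$ is a limit of inaccessibles.
\item If $\eta \in N \cap \kappa^+$, then $N \cap \eta = e_\eta[j]$.
\item If $\eta \in N \cap \alpha$, then $N \cap H_{\kappa,\eta}$ is an $\eta$-model.
\item If $\eta \in N \cap \alpha$ and $B \subseteq j$, then $B \in J(j,o(j,\eta))$ iff $\pi(B) \in J(\kappa,\eta)$, and in that case $j \notin \pi(B)$.
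\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (2) follow from elementarity and the fact that $\pi(x) = \pi[x]$ when $|x| < j$. By (2), $\pi(o(j,\eta)) = \eta$, so for (3) we can restrict $\pi$ to $H_{j,o(j,\eta)}$. The equivalence in (4) holds because for $\mu < \nu$, $H_{s,\nu}$ correctly defines $J(s,\mu)$ from $s$ and $\mu$. If $\pi(B) \in J(\kappa,\eta)$, then there is a witness for this in $N$. So $j \notin \pi(B)$ by (3).
\end{proof}

\section{Comparison Points and Sparse Sets}

For models $M$ and $N$, define the \emph{comparison point} $\beta_{M,N} := \sup(M \cap N \cap \kappa^+)$. For our models, the analogue of adequacy is automatic.

\begin{lemma}
If $\kappa_M = \kappa_N$, then $M \cap \beta_{M,N} = N \cap \beta_{M,N}$. If $\kappa_M < \kappa_N$, then $M \cap \beta_{M,N} \in N$.
\end{lemma}

\begin{proof}
If $\kappa_M \le \kappa_N$ and $\eta \in M \cap N \cap \kappa^+$, then $M \cap \eta = e_\eta[\kappa_M] \subseteq N$. So $M \cap \beta_{M,N} \subseteq N$. Now apply Lemma 1.5(1).
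\end{proof}

We record an $\alpha$-model $M$ in a condition as the set $\{ \kappa_M \} \times (M \cap \alpha)$. Models with the same critical point are merged into one row.

\begin{definition}
A \emph{side condition} is a set $X \subseteq \kappa \times \kappa^+$ such that $\dom(X)$ is a countable set of inaccessibles, $|X(s)| \le s$ for all $s \in \dom(X)$, and $e_\eta[s] \subseteq X(s)$ whenever $(s,\eta) \in X$.
\end{definition}

Lemma 2.1 then takes the following form. If $X$ is a side condition and $N$ is a model, then $X \cap N$ consists of initial segments of the rows $X(s)$ for $s < \kappa_N$. It has size less than $\kappa_N$, and therefore $X \cap N \in N$.

A condition will also exclude some models from ever being added. Call a set \emph{$\gamma$-small} if its size is less than the first inaccessible above $\gamma$.

\begin{definition}
A set $T \subseteq \kappa \times \kappa^+$ is \emph{sparse} if:
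\begin{enumerate}
\item $T^\eta \in J(\kappa,\eta)$ for all $\eta < \kappa^+$;
\item there are $\gamma$-small sets $a_\gamma$, for $\gamma < \kappa$, such that $T(t) \subseteq \bigcup_{\gamma < t} a_\gamma$ for all $t < \kappa$.
\end{enumerate}
For $s$ inaccessible, $T$ \emph{spares} $(s,\eta)$ if $s \notin T^\eta$ and $T^\eta \cap s \in J(s,o(s,\eta))$.
\end{definition}

A sparse set has size at most $\kappa$. Subsets and countable unions of sparse sets are sparse. If each of countably many sets spares a pair, then so does their union.

\begin{lemma}
For $\gamma < \kappa$, let $\mathcal T_\gamma$ be a $\gamma$-small family of sparse sets. Then the set of $(t,\eta)$ which belong to $\bigcup \mathcal T_\gamma$ for some $\gamma < t$ is sparse.
\end{lemma}

\begin{proof}
Requirement (1) follows from Lemma 1.3. For (2), fix witnesses $a^T_\delta$ for each $T$, and let $a_\varepsilon := \bigcup \{ a^T_\delta : \gamma, \delta \le \varepsilon, \ T \in \mathcal T_\gamma \}$.
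\end{proof}

\begin{notation}
For an $\alpha$-model $N$, let $T_N$ be the set of $(t,\eta)$ such that $t > \kappa_N$ and $(t,\eta) \in T$ for some sparse $T \subseteq \kappa \times \alpha$ in $N$.
\end{notation}

The set $T_N$ is sparse by Lemma 2.4. If $\eta \in N \cap \alpha$, then $T_{N \cap H_{\kappa,\eta}} = T_N \cap (\kappa \times \eta)$.

\begin{lemma}
Let $N$ be an $\alpha$-model, $j = \kappa_N$, and let $T \subseteq \kappa \times \alpha$ be sparse.
\begin{enumerate}
\item Suppose that $T \in N$, $s$ is inaccessible, and $(s,\eta) \notin N$. If $s \le j$, or if $T_N$ spares $(s,\eta)$, then $T$ spares $(s,\eta)$.
\item Suppose that $T$ spares $(j,\eta)$ for all $\eta \in N \cap \alpha$. Then there is a sparse $T' \in N$ with $T \cap N \subseteq T' \subseteq T \cup T_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choosing $\langle a_\gamma : \gamma < \kappa \rangle$ in $N$, we see that $T(t) \subseteq N$ for all $t \le j$. This handles the case that $s \le j$ and $\eta \notin N \cap \alpha$. If $s \le j$ and $\eta \in N \cap \alpha$, then $s = j$ and Lemma 1.5(4) applies. If $s > j$, use that $T^\eta \subseteq (j+1) \cup T_N^\eta$.

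(2) Let $\pi$ be the embedding of $N$, and let $\bar T := \pi^{-1}[T \cap N]$. Then $\bar T$ satisfies Definition 2.3 with $j$ in place of $\kappa$. Indeed, (1) is our hypothesis, and (2) is witnessed by the sets $\pi^{-1}[a_\gamma \cap N]$ for $\gamma < j$. So $T' := \pi(\bar T)$ is a sparse subset of $\kappa \times \alpha$. Its part in rows below $j$ is $T \cap N$. Its row $j$ is empty by (1). Its part in rows above $j$ is a subset of $T_N$.
\end{proof}

\section{The Forcing Poset}

Call $\langle Z_\xi : \xi < \kappa \rangle$ \emph{noncovering} if $Z_\xi \subseteq \xi$ for all $\xi$, and there is no unbounded $A \subseteq \kappa$ such that each $A \cap \gamma$, for $\gamma < \kappa$, is covered by countably many of the sets $Z_\xi$. For example, the sequence of empty sets is noncovering.

Let $\langle x_\eta : \eta < \kappa^+ \rangle$ list each member of $H(\kappa^+)$ cofinally often. We define $\p_\alpha$ by recursion on $\alpha \le \kappa^+$. Once $\p_\eta$ is defined, choose nice $\p_\eta$-names $\dot Z^\eta_\xi$ so that $\langle \dot Z^\eta_\xi : \xi < \kappa \rangle$ is forced to be noncovering. If $x_\eta$ is a $\p_\eta$-name, we arrange that this sequence equals $x_\eta$ in every extension in which $x_\eta$ is noncovering.

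\begin{definition}
Let $\p_\alpha$ consist of the tuples $p = (c,X,Y,T,\Phi)$ satisfying:
\begin{enumerate}
\item $c \in \mathrm{Col}(\omega_1,{<}\kappa)$;
\item $X \subseteq \kappa \times \alpha$ is a side condition;
\item $Y \subseteq \kappa \times \alpha$ is countable and disjoint from $X$, and if $(s,\eta) \in Y$, then $s$ is inaccessible and $e_\eta[s] \subseteq X(s)$;
\item $T \subseteq \kappa \times \alpha$ is sparse and spares every member of $X \cup Y$;
\item $\Phi$ is a countable set of triples $(\eta,\xi,E)$, where $\eta < \alpha$, $\xi < \kappa$, and $E \subseteq \kappa$ is countable;
\item for all $\eta < \alpha$, $p \res \eta \in \p_\eta$, and if $(\eta,\xi,E) \in \Phi$ and $s \in Y^\eta \setminus E$, then $p \res \eta$ forces that $s \notin \dot Z^\eta_\xi$.
\end{enumerate}
Here $p \res \eta$ is obtained by intersecting $X$, $Y$, and $T$ with $\kappa \times \eta$, and keeping the triples of $\Phi$ whose first entry is below $\eta$. Let $q \le p$ if each component of $q$ includes the corresponding component of $p$.
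\end{definition}

We write $c_p, X_p, Y_p, T_p, \Phi_p$ for the components of $p$, and $\supp(p)$ for the set of first entries of triples in $\Phi_p$. Unions of conditions are taken componentwise. The column $Y_p^\eta$ approximates a set having countable intersection with each $\dot Z^\eta_\xi$. By (3), each of its points is recorded as a model at earlier coordinates. Note that $\p_\alpha \subseteq H(\kappa^+)$ and $\p_{\kappa^+} = \bigcup_{\alpha < \kappa^+} \p_\alpha$.

Whenever we check that a tuple is a condition, we argue by induction on its restrictions. In particular, any instance of (6) which was already present in a weaker condition continues to hold.

\begin{lemma}
If $p \in \p_\alpha$, $\eta < \alpha$, and $u \le p \res \eta$ in $\p_\eta$, then $p \cup u \in \p_\alpha$. So $\p_\eta$ is a regular suborder of $\p_\alpha$. The union of a countable descending sequence in $\p_\alpha$ is a condition.
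\end{lemma}

\begin{proof}
The tuple $p \cup u$ agrees with $u$ at coordinates below $\eta$ and with $p$ at the others, and the closure requirements in (2) and (3) are preserved by unions. For the second statement, (4) follows from the remarks after Definition 2.3, and the other requirements are immediate.
\end{proof}

\begin{proposition}
For all $\alpha \le \kappa^+$, $\p_\alpha$ is $\kappa^+$-c.c.
\end{proposition}

\begin{proof}
Consider $\kappa^+$ many conditions. We may assume that they have the same $c_p$ and the same set $\dom(X_p \cup Y_p)$, with supremum $\delta$. Let $a_p$ be the union of $\supp(p)$ and the rows $X_p(t)$, $Y_p(t)$, $T_p(t)$ for $t \le \delta$. Then $|a_p| < \kappa$. By the $\Delta$-system lemma, there are distinct $p$ and $q$ among our conditions such that $X_p^\eta = X_q^\eta$ and $Y_p^\eta = Y_q^\eta$ for all $\eta \in a_p \cap a_q$.

We claim that $p \cup q$ is a condition. Only (4) and (6) need comment. Let $(s,\eta) \in X_p \cup Y_p$. If $\eta \in a_q$ then $(s,\eta) \in X_q \cup Y_q$, and otherwise $T_q^\eta \cap (\delta+1) = \emptyset$. In both cases $T_q$ spares $(s,\eta)$. If $\eta \in \supp(p)$ then $Y_q^\eta \subseteq Y_p^\eta$, so $\Phi_p$ gives no new instance of (6). The same holds with $p$ and $q$ exchanged.
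\end{proof}

\begin{definition}
Let $N$ be an $\alpha$-model. A condition $r \in \p_\alpha$ is an \emph{$N$-master} if $\{ \kappa_N \} \times (N \cap \alpha) \subseteq X_r$ and $T_N \subseteq T_r$.

For such an $r$, a condition $w \in N \cap \p_\alpha$ \emph{covers} $r$ if $c_r \cap N \subseteq c_w$, $X_r \cap N \subseteq X_w$, $Y_r \cap N \subseteq Y_w$, and $T_r \cap N \subseteq T_w$. A pair $(s,\eta)$ is \emph{pending} for $(r,w)$ if $(s,\eta) \in Y_w \setminus Y_r$ and $\eta \in \supp(r)$.
\end{definition}

If $r$ is an $N$-master, then Lemma 2.6(2) gives $T' \in N$ with $T_r \cap N \subseteq T' \subseteq T_r$. We call $(c_r \cap N, X_r \cap N, Y_r \cap N, T')$ a \emph{trace} of $r$. It is a member of $N$, it is componentwise included in $r$, and every condition in $N$ which includes it covers $r$.

\begin{lemma}
Let $N$ be an $\alpha$-model, $j = \kappa_N$, and $p \in N \cap \p_\alpha$. Then $p$ extends to an $N$-master. For each $\eta \in N \cap \alpha$, $p$ also has an extension $q$ with $(j,\eta) \in Y_q$.
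\end{lemma}

\begin{proof}
For the first statement, add $\{ j \} \times (N \cap \alpha)$ to $X_p$ and $T_N$ to $T_p$. For the second, add $\{ j \} \times (N \cap \eta)$ to $X_p$ and $(j,\eta)$ to $Y_p$. The old pairs are in rows below $j$, so $T_N$ spares them. The set $T_p$ spares the new pairs by Lemma 2.6(1). If $(\eta,\xi,E) \in \Phi_p$ then $\xi < j$, so $j$ is forced not to be in $\dot Z^\eta_\xi$.
\end{proof}

The next lemma shows that pending pairs are the only obstacle to amalgamation.

\begin{lemma}
Let $N$ be an $\alpha$-model, let $r \in \p_\alpha$ be an $N$-master, and let $w \in N \cap \p_\alpha$ cover $r$. Let $\eta \le \alpha$, and let $u \in \p_\eta$ extend $r \res \eta$ and $w \res \eta$. Assume that whenever $(s,\zeta)$ is pending and $\zeta \ge \eta$, then $\zeta = \eta$ and $u$ forces that $s \notin \dot Z^\eta_\xi$ for all $(\eta,\xi,E) \in \Phi_r$. Then $u \cup r \cup w$ is a condition. In particular, if no pair is pending, then $r$ and $w$ are compatible.
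\end{lemma}

\begin{proof}
Below $\eta$ the union agrees with $u$. We check (3), (4), and (6) at the other coordinates. Note that $c_w$, $X_w$, $Y_w$, and $\Phi_w$ are subsets of $N$.

(3) The set $X_r \cap Y_w$ is a subset of $X_w \cap Y_w$, so it is empty. Similarly, $X_w \cap Y_r$ is empty.

(4) Since $T_r \cap N \subseteq T_w$, the set $T_r$ spares the members of $X_w \cup Y_w$. A member of $X_r \cup Y_r$ which is in $N$ is in $X_w \cup Y_w$, so $T_w$ spares it. The other members are spared by $T_w$ by Lemma 2.6(1), since $T_N \subseteq T_r$.

(6) The triples in $\Phi_r$ are handled by the hypothesis. Let $(\zeta,\xi,E) \in \Phi_w$ and $s \in Y_r^\zeta$. Either $s < \kappa_N$ and $s \in Y_w^\zeta$, or $s \ge \kappa_N > \xi$. So (6) holds.

For the last statement, take $\eta = 0$ and let $u$ be given by the function $c_r \cup c_w$.
\end{proof}

\section{Amalgamation over a Model}

Recall that $q$ is \emph{$(N,\p_\alpha)$-generic} if for every dense $D \subseteq \p_\alpha$ in $N$, the set $D \cap N$ is predense below $q$. The same then holds for every predense set in $N$.

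\begin{thm}
Let $\alpha < \kappa^+$ and let $N$ be an $\alpha$-model. Then every $N$-master is $(N,\p_\alpha)$-generic.
\end{thm}

The proof, which takes up this section, is by induction on $\alpha$. Assume the theorem for all smaller ordinals and all models. Fix $N$, with embedding $\pi$ and $j = \kappa_N$. For $\beta \in N \cap (\alpha+1)$, a \emph{master} in $\p_\beta$ means an $(N \cap H_{\kappa,\beta})$-master. Extensions of masters are masters, and so are their restrictions to ordinals in $N$.

For any set $A \subseteq N \cap H(\kappa^+)$, let $A^* := \pi(\pi^{-1}[A])$. Then $A^* \in N$ and $A^* \cap N = A$.

Let $\eta \in N \cap \alpha$ and let $r \in \p_\eta$ be a master. A \emph{residue} of $r$ is a condition $u \in N \cap \p_\eta$ which covers $r$, and all of whose extensions in $N \cap \p_\eta$ are compatible with $r$.

\begin{lemma}
Let $\eta \in N \cap \alpha$ and let $r \in \p_\eta$ be a master. Then every $v \in N \cap \p_\eta$ which is compatible with $r$ extends to a residue of $r$.
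\end{lemma}

\begin{proof}
We may assume that $r \le v$. The conditions below $v$ which include a fixed trace of $r$ form an open set $O \in N$, and $r \in O$. By the inductive hypothesis, $r$ is compatible with some $v' \in O \cap N$.

Suppose that no extension of $v'$ is a residue of $r$. Then the set $A$ of members of $N \cap \p_\eta$ which are incompatible with $r$ or with $v'$ is dense in $N \cap \p_\eta$. By elementarity, $A^*$ is dense in $\p_\eta$. A common extension of $r$ and $v'$ is a master which is incompatible with every member of $A^* \cap N$. This contradicts the inductive hypothesis.
\end{proof}

The next lemma is the only place where we use that our sequences are noncovering.

\begin{lemma}
Let $\eta \in N \cap \alpha$, let $r \in \p_\eta$ be a master, and let $\Xi \subseteq \kappa$ be countable. For $s < j$, let $R_s$ be the set of $p \le r$ in $\p_\eta$ which force that $s \notin \bigcup_{\xi \in \Xi} \dot Z^\eta_\xi$. Then there are densely many $u$ in $N \cap \p_\eta$ such that either:
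\begin{enumerate}
\item $u$ is incompatible with $r$, or
\item there is $\gamma < j$ such that whenever $\gamma < s < j$, every extension of $u$ in $N \cap \p_\eta$ is compatible with a member of $R_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $u \in N \cap \p_\eta$ has no such extension. Let $A$ be the set of $(s,v) \in j \times (N \cap \p_\eta)$ such that $v$ is incompatible with every member of $R_s$. Then for all $v \le u$ in $N$ and $\gamma < j$, there is $(s,v') \in A$ with $s > \gamma$ and $v' \le v$. Let $\dot B \in N$ be a name for
$$
\{ s : \exists v \in \dot G \ (s,v) \in A^* \}.
$$
By elementarity, $u$ forces that $\dot B$ is unbounded in $\kappa$.

Since (1) fails, there is a generic filter $G$ on $\p_\eta$ containing $u$ and $r$. Let $B := \dot B^G$. By the inductive hypothesis, $N[G] \cap \kappa = j$ and $N[G] \cap \p_\eta = N \cap \p_\eta$. So for each $s \in B \cap j$ there is $v \in G$ with $(s,v) \in A$. Then $G$ is disjoint from $R_s$, and therefore $s \in \bigcup_{\xi \in \Xi} Z^\eta_\xi$.

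Thus for every $\gamma \in N[G] \cap \kappa$, $B \cap \gamma$ is covered by countably many of the sets $Z^\eta_\xi$. Since $N[G] \prec H_{\kappa,\alpha}[G]$, this holds for every $\gamma < \kappa$. But $\langle Z^\eta_\xi : \xi < \kappa \rangle$ is noncovering, so we have a contradiction.
\end{proof}

Now fix a dense open set $D \subseteq \p_\alpha$ in $N$ and a master $q \in D$. To prove Theorem 4.1, it suffices to find a member of $D \cap N$ which is compatible with $q$.

Let $\chi$ be a sufficiently large regular cardinal. Fix a continuous increasing chain $\langle Q_\gamma : \gamma < j \rangle$ of elementary substructures of $H(\chi)$ of size less than $j$, such that $\pi, \alpha, q, z_0 \in Q_0$, $\gamma \subseteq Q_\gamma$, and every countable subset of $Q_\gamma$ is in $Q_{\gamma+1}$. Define
$$
\gamma_0 := \sup(Q_0 \cap j), \qquad z := \pi(\langle Q_\gamma \cap H(j^+) : \gamma < j \rangle).
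$$
Call $s$ \emph{good} if $\gamma_0 < s < j$, $s$ is inaccessible, and $Q_s \cap j = s$. In that case $Q_s$ contains all of its countable subsets, and $Q_s \cap N \cap \zeta = e_\zeta[s]$ for all $\zeta \in Q_s \cap N \cap \kappa^+$.

For $\gamma_0 < s < \kappa$ and $\eta \in e_\alpha[s]$, let $M(s,\eta)$ be an $\eta$-model with critical point $s$ which contains $z$, if there is one. By elementarity, we can take this partial function to be in $N$. Let $T_0$ be the union of all the sets $T_{M(s,\eta)}$ together with
$$
\{ (s,\eta) : \gamma_0 < s < \kappa, \ \eta \in e_\alpha[s], \ M(s,\eta) \text{ is undefined} \}.
$$
The displayed set is sparse, as witnessed by $(z,z_0)$ and the sets $a_\gamma = e_\alpha[\gamma+1]$. So $T_0$ is sparse by Lemma 2.4. Also $T_0 \in N$, and $T_0(t)$ is empty for $t \le \gamma_0$.

\begin{lemma}
Suppose that $s < j$ and $M = M(s,\eta)$ is defined. Then $s$ is good. If $D' \in Q_s$ is dense in $N \cap \p_\eta$, then every $M$-master is compatible with a member of $D' \cap Q_s$.
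\end{lemma}

\begin{proof}
For $\gamma < s$, the set $z(\gamma) = \pi[Q_\gamma \cap H(j^+)]$ is in $M$ and has size less than $\kappa$. Hence $\pi[Q_s \cap H(j^+)] \subseteq M$. In particular, $Q_s \cap j \subseteq M \cap \kappa = s$, so $s$ is good.

The poset $N \cap \p_\eta$ is isomorphic to $\pi^{-1}(\p_\eta)$, which is $j^+$-c.c. So in $Q_s$ there is a sequence $\langle u_i : i < j \rangle$ of members of $D'$ which is predense in $N \cap \p_\eta$. Then $\pi(\langle \pi^{-1}(u_i) : i < j \rangle)$ is in $M$. It enumerates a predense subset of $\p_\eta$ whose intersection with $M$ is $\{ u_i : i < s \} \subseteq Q_s$. Now apply the inductive hypothesis to $M$.
\end{proof}

Let $\beta \in N \cap (\alpha+1)$. A \emph{$\beta$-pair} is a pair $(r,w)$ such that $r \in \p_\beta$ is a master, $w \in N \cap \p_\beta$ covers $r$, and $T_0 \cap (\kappa \times \beta) \subseteq T_w$. The union of a countable descending sequence of $\beta$-pairs is a $\beta$-pair. A $\beta$-pair is \emph{$s$-aligned} if $s$ is good, $r \in Q_s$, and every pending pair $(t,\zeta)$ has $t \ge s$.

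\begin{lemma}
Let $(r,w)$ be $s$-aligned, let $(t,\zeta)$ be pending, and let $\eta \le \zeta$ be in $\supp(r) \cap N$. Then $M(t,\eta)$ is defined and $w \res \eta$ is an $M(t,\eta)$-master. If $\eta < \zeta$, then $(t,\eta) \notin Y_w$.
\end{lemma}

\begin{proof}
Both $\eta$ and $\zeta$ are in $Q_s \cap N \cap \alpha = e_\alpha[s] \subseteq e_\alpha[t]$. If $\eta < \zeta$, then $\eta \in e_\zeta[s] \subseteq e_\zeta[t]$, so $(t,\eta)$ is in $X_w$ and not in $Y_w$. In any case $(t,\eta) \in X_w \cup Y_w$. Hence $(t,\eta) \notin T_0$, and $M(t,\eta)$ is defined. Finally, $M(t,\eta) \cap \eta = e_\eta[t] \subseteq X_w(t)$ and $T_{M(t,\eta)} \subseteq T_0 \cap (\kappa \times \eta) \subseteq T_w$.
\end{proof}

\begin{proposition}
Let $\beta \in N \cap (\alpha+1)$, and let $(r,w)$ be a $\beta$-pair which is $s$-aligned for some $s$. Then $r$ and $w$ are compatible.
\end{proposition}

\begin{proof}
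We use induction on $\beta$. Call a $\beta$-pair \emph{bad} if it is a counterexample. By Lemma 3.6, a bad pair $(r,w)$ has a pending pair. The least $s$ such that some $(s,\eta)$ is pending will be called the \emph{level} of $(r,w)$. By Lemmas 4.4 and 4.5, a bad pair of level $s$ is $s$-aligned.

\bigskip

\noindent \textbf{Main Claim.} Every bad pair extends to a bad pair of larger level.

\bigskip

Let $(r,w)$ be bad of level $s$, and let $(s,\eta)$ be pending. By Lemma 4.5, $\eta$ is unique. The pair $(r \res \eta, w \res \eta)$ is an $s$-aligned $\eta$-pair, so its members are compatible by induction. Fix a residue $v \le w \res \eta$ of $r \res \eta$.

Apply Lemma 4.3 to $r \res \eta$ and $\Xi := \{ \xi : \exists E \ (\eta,\xi,E) \in \Phi_r \}$. The resulting dense set is in $Q_s$, and $v$ is an $M(s,\eta)$-master. By Lemma 4.4, $v$ is compatible with some $u \in Q_s$ from this dense set. Since $v$ is a residue, $u$ satisfies Lemma 4.3(2). By elementarity there is a witness $\gamma$ in $Q_s \cap j = s$. It follows that $w \res \eta$ is compatible with a member of $R_s$.

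If $(s,\eta)$ were the only pending pair with second entry at least $\eta$, then $r$ and $w$ would be compatible by Lemma 3.6. So there is a least $t > s$ such that $(t,\zeta)$ is pending for some $\zeta \ge \eta$. By Lemma 4.5, $w \res \eta$ is an $M(t,\eta)$-master. We will use the following fact repeatedly.

\begin{enumerate}
\item[$(\dagger)$] Let $O \in Q_t$ be an open set of masters in $\p_\eta$. Suppose that $v \le w \res \eta$ is in $N \cap \p_\eta$ and is compatible with a member of $O$. Then $v$ extends to a residue of a member of $O \cap Q_t$.
\end{enumerate}

To prove $(\dagger)$, first extend $v$ so that it is a residue of some member of $O$. Let $D'$ be the set of $u \in N \cap \p_\eta$ which are either incompatible with all members of $O$ or are a residue of one of them. Then $D' \in Q_t$, and $D'$ is dense in $N \cap \p_\eta$ by Lemma 4.2. By Lemma 4.4, $v$ has a common extension $v' \in N$ with some $u \in D' \cap Q_t$. As $v'$ is compatible with a member of $O$, $u$ is a residue of a member of $O$. By elementarity this member can be found in $Q_t$, and $v'$ is also a residue of it.

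Now $R_s \in Q_t$. By $(\dagger)$, fix $p_0 \in R_s \cap Q_t$ and a residue $v_0 \le w \res \eta$ of $p_0$. Suppose that $p_n \in Q_t$ and its residue $v_n$ are given. The set
$$
S_n := Y_{v_n} \cap (t \times \supp(p_n))
$$
is a countable subset of $Q_t$, and so is in $Q_t$. Let $O_n$ be the set of $p \le p_n$ in $\p_\eta$ with $S_n \subseteq Y_p$. Any common extension of $p_n$ and $v_n$ is in $O_n$. By $(\dagger)$, fix $p_{n+1} \in O_n \cap Q_t$ and a residue $v_{n+1} \le v_n$ of $p_{n+1}$.

Let $r^- := r \cup \bigcup_n p_n$ and $w' := w \cup \bigcup_n v_n$. These are conditions by Lemma 3.2, and $w'$ covers $r^-$. Define $r'$ from $r^-$ by adding $\{ s \} \times e_\eta[s]$ to $X_{r^-}$ and $(s,\eta)$ to $Y_{r^-}$. The added pairs lie in the corresponding components of $w'$. Since $w'$ covers $r^-$, requirements (3) and (4) of Definition 3.1 hold for $r'$. Requirement (6) holds because $p_0 \in R_s$. So $(r',w')$ is a $\beta$-pair, and $r' \in Q_t$.

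Let $(t',\zeta)$ be pending for $(r',w')$. If $\zeta < \eta$ and $t' < t$, then this pair is in some $S_n$ and hence in $Y_{r'}$, which is false. If $\zeta \ge \eta$, then it was pending for $(r,w)$ and is not $(s,\eta)$, so $t' \ge t$. Thus $(r',w')$ is $t$-aligned. It is bad, since it extends $(r,w)$. This proves the main claim.

\bigskip

Suppose that there is a bad pair. We define a descending sequence $\langle (r_\nu,w_\nu) : \nu < \omega_1 \rangle$ of bad pairs with strictly increasing levels $s_\nu$. At successor stages use the main claim. At a limit stage $\nu$, take unions. Then $r_\nu$ and $w_\nu$ are incompatible, so they have a pending pair $(s,\eta)$, and we take $s$ least. This pair is pending for $(r_\mu,w_\mu)$ for all large enough $\mu < \nu$. So $s$ is good and $s > s_\mu$ for all $\mu < \nu$. Each $r_\mu$ is in $Q_s$, and therefore so is $r_\nu$. Hence $(r_\nu,w_\nu)$ is bad of level $s$.

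For each limit $\nu < \omega_1$, there is $\mu < \nu$ with $s_\nu \in \dom(Y_{w_\mu})$. By Fodor's lemma, one $\mu$ works for uncountably many $\nu$. But $Y_{w_\mu}$ is countable.
\end{proof}

\begin{proof}[Proof of Theorem 4.1]
The set $T_0$ spares every $(s,\eta) \in X_q \cup Y_q$. For if $s < j$ then $s \le \gamma_0$, and otherwise Lemma 2.6(1) applies. So adding $T_0$ to $T_q$ gives a condition, which is in $D$. Let $S := (\gamma_0+1) \times (\supp(q) \cap N)$, and fix a trace of $q$. The trace and the sets $S$, $Y_q \cap S$, and $T_0$ are in $N$. By elementarity, there is $w \in D \cap N$ which includes the trace and satisfies
$$
T_0 \subseteq T_w, \qquad Y_w \cap S = Y_q \cap S.
$$
Then $(q,w)$ is an $\alpha$-pair. If no pair is pending, we are done by Lemma 3.6. Otherwise let $(s,\eta)$ be pending with $s$ least. Then $s > \gamma_0$, $\eta \in Q_0 \cap N \cap \alpha \subseteq e_\alpha[s]$, and $(s,\eta) \notin T_0$. So $M(s,\eta)$ is defined and $s$ is good. Hence $(q,w)$ is $s$-aligned, and $q$ and $w$ are compatible by Proposition 4.6.
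\end{proof}

\section{The Dichotomy}

\begin{thm}
The poset $\p_{\kappa^+}$ forces that $\kappa = \omega_2$, and that \textsf{CH} and $(D)$ hold.
\end{thm}

\begin{proof}
Let $G$ be generic, and let $G_\alpha := G \cap \p_\alpha$. By Proposition 3.3, every subset of $\kappa \times \kappa$ in $V[G]$ has a $\p_\alpha$-name in $H(\kappa^+)$ for some $\alpha < \kappa^+$.

Suppose that $p \in \p_\alpha$, and that $\dot f$ is such a name for a function from some $\gamma < \kappa$ into $\kappa$. Take an $\alpha$-model $N$ containing $p$, $\dot f$, and $\gamma$. By Lemma 3.5 and Theorem 4.1, some extension of $p$ forces that $\dot f$ maps into $\kappa_N$. So $\kappa$ remains regular. The poset is countably closed and has $\mathrm{Col}(\omega_1,{<}\kappa)$ as a regular suborder. Hence $\kappa = \omega_2$ and \textsf{CH} holds in $V[G]$.

Let $\mathcal Z \in V[G]$ be a family for which (II) fails. Then every member of $\mathcal Z$ is bounded in $\kappa$. Enumerate $\mathcal Z \cup \{ \emptyset \}$, with repetitions, as $\langle Z_\xi : \xi < \kappa \rangle$ so that $Z_\xi \subseteq \xi$. This sequence is noncovering in $V[G]$, and hence in every $V[G_\eta]$ which contains it. So for some $\eta$ it is the interpretation of $\langle \dot Z^\eta_\xi : \xi < \kappa \rangle$.

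Let $Y := \bigcup \{ Y_p^\eta : p \in G \}$. By Lemma 3.5 and genericity, $Y$ is unbounded in $\kappa$. For any $p$ and $\xi$ we can add $(\eta,\xi,Y_p^\eta)$ to $\Phi_p$, and this forces that $Y \cap Z_\xi \subseteq Y_p^\eta$. So $Y$ witnesses (I).
\end{proof}

\begin{proposition}
Assume $(D)$, and consider a graph on $\omega_2$ with no independent set of size $\omega_2$. Then there is $A \subseteq \omega_2$ of size $\omega_2$ such that for every $\gamma < \omega_2$, there is a countable $F \subseteq \omega_2 \setminus \gamma$ such that each member of $A \cap \gamma$ is adjacent to a member of $F$.
\end{proposition}

\begin{proof}
Let $Z_\beta$ be the set of neighbors of $\beta$ below $\beta$. Suppose that $\{ y_i : i < \omega_2 \}$, listed in increasing order, witnesses (I) for these sets. For $i$ of cofinality $\omega_1$, the set $\{ k < i : y_k \in Z_{y_i} \}$ is bounded below $i$. By Fodor's lemma there is a single bound on a stationary set, and this gives an independent set of size $\omega_2$.

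So some set $A'$ witnesses (II). For $\gamma$ of cofinality $\omega_1$, fix a countable $F_\gamma$ with $A' \cap \gamma \subseteq \bigcup_{\beta \in F_\gamma} Z_\beta$. There is $\delta$ such that $F_\gamma \cap \gamma \subseteq \delta$ for stationarily many $\gamma$. For these $\gamma$, the sets $F_\gamma \setminus \gamma$ show that $A := A' \setminus \delta$ is as required.
\end{proof}

The principle $\mathrm{Pr}_1(\omega_2,\omega_2,2,\omega_1)$ asserts that there is $c : [\omega_2]^2 \to 2$ such that for every family of $\omega_2$ pairwise disjoint countable subsets of $\omega_2$ and every $i < 2$, there are $a < b$ in the family with $c$ constantly $i$ on $a \times b$. The next corollary finishes the proof of Theorem A.

\begin{corollary}
Assume $(D)$. Then $\mathrm{Pr}_1(\omega_2,\omega_2,2,\omega_1)$ fails, and $\omega_2 \to (\omega_2,(\omega_1^k:n))^2$ for all $k, n < \omega$.
\end{corollary}

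\begin{proof}
Given $c$, consider the graph of pairs of color $1$. If it has an independent set of size $\omega_2$, then the singletons from that set omit color $1$. Otherwise let $A$ be as in Proposition 5.2. By recursion on $i < \omega_2$, choose $\gamma_i$ above all of the earlier sets $a_k$, a set $F_i$ for $\gamma_i$ as in that proposition, and $\alpha_i \in A \setminus \gamma_i$. Let $a_i := \{ \alpha_i \} \cup F_i$. For $k < i$, $\alpha_k$ is adjacent to a member of $F_i$. So $c$ is not constantly $0$ on $a_k \times a_i$.

For the second statement, let $H \subseteq A$ have order type $\omega_1^k$. Choose countable sets $F_0 < \cdots < F_{n-1}$ above $H$ such that the neighborhoods of the members of each $F_i$ cover $H$. Then $H$ is a countable union of sets each having $n$ common neighbors above $H$. By induction on $k$, whenever $\omega_1^k$ is a countable union of sets, one of them has order type $\omega_1^k$.
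\end{proof}

\section{A Negative Partition Relation}

We now work in \textsf{ZFC}. Fix injections $b_\beta : \beta \to \omega_1$ for $\beta < \omega_2$, and $i_\xi : \xi \to \omega$ for $\xi < \omega_1$. Fix nondecreasing functions $g_\beta : \omega_1 \to \omega_1$, for $\beta < \omega_2$, which are strictly increasing in $\beta$ modulo countable sets.

Let $\mathfrak b(\omega_1)$ be the least size of a family of functions from $\omega_1$ to $\omega_1$ which is unbounded modulo countable sets. Then $\mathfrak b(\omega_1) \ge \omega_2$. If equality holds, we choose the functions $g_\beta$ to form an unbounded family. We give one construction for each of the two cases.

The first resembles Prikry's coloring (\cite{prikry}). It uses that the countable sets $b_\beta^{-1}[t]$, for different $\beta$, agree on an initial segment for club many $t$.

\begin{proposition}
Assume \textsf{CH} and $\mathfrak b(\omega_1) > \omega_2$. Then there is a graph on $\omega_2$ such that for every countably infinite $F \subseteq \omega_2$, all but countably many $\alpha < \min(F)$ are adjacent to some but not all members of $F$. In particular, there is no clique and no independent set of order type $\omega_1+\omega$.
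\end{proposition}

\begin{proof}
By \textsf{CH}, there are $\omega_2$ such sets $F$, and we can list the countably infinite subsets of $\omega_1$ as $\langle u_i : i < \omega_1 \rangle$. For each $F$ and all large enough $t < \omega_1$, the set $\{ g_\beta(t) : \beta \in F \}$ is infinite, so it equals $u_{h_F(t)}$ for some $h_F(t) < \omega_1$. Fix $h$ which dominates every $h_F$ modulo countable sets. For each $t$, choose $Z_t \subseteq \omega_1$ such that both $Z_t$ and its complement meet each of the countably many sets $u_i$ with $i < h(t)$.

For each $F$, let $C_F$ be the club of $t < \omega_1$ such that $b_\beta^{-1}[t] \cap \min(F)$ is the same for all $\beta \in F$. There is a club $C$ containing $0$ such that each $C \setminus C_F$ is countable. To get one, take the limit ordinals closed under a function dominating all of the functions $t \mapsto \min(C_F \setminus (t+1))$. For $\alpha < \beta$, let
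$$
t(\alpha,\beta) := \max(C \cap (b_\beta(\alpha)+1)).
$$
Make $\alpha$ and $\beta$ adjacent if $g_\beta(t) \in Z_t$, where $t = t(\alpha,\beta)$.

Given $F$, fix $t_0 \in C$ such that $C \setminus t_0 \subseteq C_F$ and $h_F(t) < h(t)$ for all $t \ge t_0$. Let $\alpha < \min(F)$ be outside the countable set $\bigcup_{\beta \in F} b_\beta^{-1}[t_0]$. Then $t(\alpha,\beta)$ has the same value $t \ge t_0$ for all $\beta \in F$. By the choice of $Z_t$, $\alpha$ is adjacent to some but not all members of $F$.
\end{proof}

The second construction uses Todor\v cevi\'c's walks (\cite{walks}). The role of the unbounded family is suggested by his partitions of $\omega_1$ in \cite{problems}.

For each limit $\beta < \omega_2$ fix a club $C_\beta \subseteq \beta$ of order type at most $\omega_1$, and let $C_{\beta+1} := \{ \beta \}$. The walk from $\beta$ to $\alpha \le \beta$ is the sequence $\beta = \beta_0 > \cdots > \beta_n = \alpha$, where $\beta_{k+1} = \min(C_{\beta_k} \setminus \alpha)$. Define
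$$
\Tr(\alpha,\beta) := \{ \beta_0,\ldots,\beta_n \}, \quad \rho_2(\alpha,\beta) := n, \quad \lambda(\alpha,\beta) := \sup \bigcup_{k < n} (C_{\beta_k} \cap \alpha).
$$
We need three facts.

\begin{enumerate}
\item[(a)] If $\delta < \beta$ has cofinality $\omega_1$, then $\lambda(\delta,\beta) < \delta$, since proper initial segments of the sets $C_\gamma$ are countable. If $\lambda(\delta,\beta) < \alpha < \delta$, then $C_\gamma \cap \alpha = C_\gamma \cap \delta$ for all $\gamma > \delta$ in $\Tr(\delta,\beta)$. Hence $\Tr(\alpha,\beta) = \Tr(\delta,\beta) \cup \Tr(\alpha,\delta)$.
\item[(b)] The set $\{ \alpha < \delta : \rho_2(\alpha,\delta) \le n \}$ has order type at most $\omega_1^n$. This follows by induction on $n$, dividing the set according to the first step of the walk. It is a form of the Milner--Rado decomposition (\cite{mr}).
\item[(c)] For $\gamma < \beta$, let $d(\gamma,\beta) < \omega_1$ code the pair $(b_\beta(\gamma),g_\beta(b_\beta(\gamma)))$. If $\beta < \beta'$, then $d(\gamma,\beta) = d(\gamma,\beta')$ for only countably many $\gamma < \beta$. For $b_\beta$ is injective, and $g_\beta$ and $g_{\beta'}$ agree only countably often.
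\end{enumerate}

\begin{definition}
For $\alpha < \delta < \omega_2$, let $\xi(\alpha,\delta) := \ot(C_\delta \cap \alpha)$, and let $K(\alpha,\delta)$ be the finite set
$$
\{ x < \xi(\alpha,\delta) : i_{\xi(\alpha,\delta)}(x) \le \rho_2(\alpha,\delta) \}.
$$
Let $\mathcal G$ be the graph in which $\alpha < \beta$ are adjacent if there is $\delta > \alpha$ in $\Tr(\alpha,\beta)$ satisfying:
\begin{enumerate}
\item $b_\delta(\alpha) \le g_\beta(\xi(\alpha,\delta))$;
\item $d(\gamma,\beta) \in K(\alpha,\delta)$ for all $\gamma \in \Tr(\alpha,\beta)$ with $\delta \le \gamma < \beta$.
\end{enumerate}
\end{definition}

\begin{proposition}
There are no sets $H < B$ of order types $\omega_1^2$ and $\omega$ such that every member of $H$ is adjacent in $\mathcal G$ to every member of $B$.
\end{proposition}

\begin{proof}
Suppose that there are. The set $H$ has uncountably many limit points of cofinality $\omega_1$ below $\min(B)$. By (c), we can fix one of them, $\sigma$, such that the ordinals $d(\sigma,\beta)$, for $\beta \in B$, are distinct.

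The ordinal $\lambda := \sup_{\beta \in B} \lambda(\sigma,\beta)$ is less than $\sigma$. There are only countably many $\alpha < \sigma$ such that $b_\delta(\alpha) \le g_\beta(\xi(\sigma,\delta))$ for some $\beta \in B$ and some $\delta > \sigma$ in $\Tr(\sigma,\beta)$. Fix $\alpha \in H \cap (\lambda,\sigma)$ which is not one of them.

Consider $\beta \in B$, and let $\delta$ witness that $\alpha$ and $\beta$ are adjacent. If $\delta > \sigma$, then by (a), $\delta \in \Tr(\sigma,\beta)$ and $\xi(\alpha,\delta) = \xi(\sigma,\delta)$. Then requirement (1) contradicts the choice of $\alpha$. So $\delta \in \Tr(\alpha,\sigma)$, and requirement (2) gives that $d(\sigma,\beta) \in K(\alpha,\delta)$. Thus the infinitely many ordinals $d(\sigma,\beta)$ all lie in the finite set
$$
\bigcup \{ K(\alpha,\delta) : \delta \in \Tr(\alpha,\sigma), \ \delta > \alpha \},
$$
which is impossible.
\end{proof}

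\begin{proposition}
If $\mathfrak b(\omega_1) = \omega_2$, then $\mathcal G$ has no independent set of size $\omega_2$.
\end{proposition}

\begin{proof}
Let $Y \subseteq \omega_2$ have size $\omega_2$. Let $\delta$ be the supremum of the first $\omega_1^{\omega+2}$ members of $Y$, so that $\delta$ has cofinality $\omega_1$. The sets
$$
Y_\xi := \{ \alpha \in Y \cap \delta : \xi(\alpha,\delta) = \xi \},
$$
for $\xi < \omega_1$, divide $Y \cap \delta$ into consecutive intervals which are bounded in $\delta$. Uncountably many of them have order type at least $\omega_1^\omega$. For otherwise a tail of $Y \cap \delta$ would have order type at most $\omega_1^{\omega+1}$. By (b), $\rho_2(\cdot,\delta)$ is unbounded on each such $Y_\xi$.

Fix $Y' \subseteq Y \setminus (\delta+1)$ of size $\omega_2$, an ordinal $\lambda < \delta$, and a finite set $a \subseteq \omega_1$ such that for all $\beta \in Y'$,
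$$
\lambda(\delta,\beta) = \lambda, \qquad \{ d(\gamma,\beta) : \gamma \in \Tr(\delta,\beta), \ \gamma < \beta \} = a.
$$
Let $U$ be the uncountable set of $\xi > \max(a)$ such that $Y_\xi$ lies above $\lambda$ and has order type at least $\omega_1^\omega$. For $\xi \in U$, choose $\alpha_\xi \in Y_\xi$ with $\rho_2(\alpha_\xi,\delta) \ge \max(i_\xi[a])$. Then $a \subseteq K(\alpha_\xi,\delta)$.

Let $f(\xi) := b_\delta(\alpha_\xi)$. We claim that $f(\xi) \le g_\beta(\xi)$ for some $\xi \in U$ and $\beta \in Y'$. Otherwise, since each $g_\beta$ is nondecreasing, the function $t \mapsto f(\min(U \setminus t))$ bounds $g_\beta$ for all $\beta \in Y'$. As $Y'$ is cofinal in $\omega_2$, it then bounds the whole family modulo countable sets, which is false.

For such $\xi$ and $\beta$, fact (a) shows that $\delta$ witnesses that $\alpha_\xi$ and $\beta$ are adjacent. So $Y$ is not independent.
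\end{proof}

\begin{proof}[Proof of Theorem B]
If \textsf{CH} fails, we use Sierpi\'nski's graph. Fix distinct reals $r_\alpha$ for $\alpha < \omega_2$, and make $\alpha < \beta$ adjacent if $r_\alpha < r_\beta$. This graph has no uncountable clique and no uncountable independent set. If \textsf{CH} holds and $\mathfrak b(\omega_1) > \omega_2$, apply Proposition 6.1. If $\mathfrak b(\omega_1) = \omega_2$, apply Propositions 6.3 and 6.4.
\end{proof}

Propositions 6.1, 6.3, and 6.4 also show that \textsf{CH} implies $\omega_2 \not\to (\omega_2,(\omega_1^2:\omega))^2$. So the finite number $n$ in Theorem A cannot be replaced by $\omega$.

\begin{thebibliography}{99}

\bibitem{am} D. Asper\'o and M. A. Mota, Forcing consequences of PFA together with the continuum large, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{er} P. Erd\H os and R. Rado, A partition calculus in set theory, \emph{Bull. Amer. Math. Soc.} 62 (1956).

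\bibitem{fh} M. Foreman and A. Hajnal, A partition relation for successors of large cardinals, \emph{Math. Ann.} 325 (2003).

\bibitem{hajnal} A. Hajnal, Some results and problems on set theory, \emph{Acta Math. Acad. Sci. Hungar.} 11 (1960).

\bibitem{hl} A. Hajnal and J. Larson, Partition relations, in \emph{Handbook of Set Theory}, Springer, 2010.

\bibitem{krueger} J. Krueger, Forcing with adequate sets of models as side conditions, \emph{Math. Log. Q.} 63 (2017).

\bibitem{krueger2} J. Krueger, Combinatorial properties related to the higher Baumgartner's axiom, arXiv:2603.20905.

\bibitem{laver} R. Laver, An $(\aleph_2,\aleph_2,\aleph_0)$-saturated ideal on $\omega_1$, in \emph{Logic Colloquium '80}, North-Holland, 1982.

\bibitem{ls} R. Laver and S. Shelah, The $\aleph_2$-Souslin hypothesis, \emph{Trans. Amer. Math. Soc.} 264 (1981).

\bibitem{magidor} M. Magidor, On the role of supercompact and extendible cardinals in logic, \emph{Israel J. Math.} 10 (1971).

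\bibitem{mr} E. C. Milner and R. Rado, The pigeon-hole principle for ordinal numbers, \emph{Proc. London Math. Soc.} 15 (1965).

\bibitem{mitchell} W. Mitchell, $I[\omega_2]$ can be the nonstationary ideal on $\mathrm{Cof}(\omega_1)$, \emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{mv} R. Mohammadpour and B. Veli\v ckovi\'c, Guessing models and the approachability ideal, \emph{J. Math. Log.} 21 (2021).

\bibitem{neeman} I. Neeman, Forcing with sequences of models of two types, \emph{Notre Dame J. Form. Log.} 55 (2014).

\bibitem{prikry} K. Prikry, On a problem of Erd\H os, Hajnal and Rado, \emph{Discrete Math.} 2 (1972).

\bibitem{radin} L. Radin, Adding closed cofinal sequences to large cardinals, \emph{Ann. Math. Logic} 22 (1982).

\bibitem{rt} D. Raghavan and S. Todor\v cevi\'c, Suslin trees, the bounding number, and partition relations, \emph{Israel J. Math.} 225 (2018).

\bibitem{sh1} S. Shelah, Colouring and non-productivity of $\aleph_2$-c.c., \emph{Ann. Pure Appl. Logic} 84 (1997).

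\bibitem{sh2} S. Shelah, The colouring existence theorem revisited, \emph{Acta Math. Hungar.} 159 (2019).

\bibitem{todor} S. Todor\v cevi\'c, Forcing positive partition relations, \emph{Trans. Amer. Math. Soc.} 280 (1983).

\bibitem{problems} S. Todor\v cevi\'c, \emph{Partition Problems in Topology}, Amer. Math. Soc., 1989.

\bibitem{walks} S. Todor\v cevi\'c, \emph{Walks on Ordinals and Their Characteristics}, Birkh\"auser, 2007.

\end{thebibliography}

\end{document}
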